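\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}{Example}
\newtheorem*{Problem}{Problem}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\begin{document}
\sloppy
\title{Commensurability of hyperbolic Coxeter groups with two-sided walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify up to commensurability the word hyperbolic Coxeter groups, of any dimension, whose boundary is connected, has no local cut points and is cut into exactly two pieces by every wall. Unless such a group is an arithmetic reflection group of a real hyperbolic space, its commensurability class contains a largest group of the same kind, and all the others are reflection subgroups of finite index in it. The abstract commensurator acts on the Davis-Vinberg complex of this largest group. It follows that commensurability of these groups can be decided from their Coxeter diagrams.
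\end{abstract}

\section{Introduction and preliminaries}

This paper is about the extent to which a Coxeter system is determined by a subgroup of finite index in its group.

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $m(s,t)$ be the order of $st$. Its \emph{diagram} has vertex set $S$ and an edge labelled $m(s,t)$ whenever $2\le m(s,t)<\infty$. We write $W_T$ for the subgroup generated by $T\subset S$, and $\Sigma(W,S)$ for the Davis-Vinberg complex. A \emph{reflection subgroup} is a subgroup generated by conjugates of elements of $S$. It is again a Coxeter group (\cite{Dy}). Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. The \emph{abstract commensurator} $\Comm(W)$ consists of the isomorphisms between subgroups of finite index in $W$, two of them being identified if they agree on a subgroup of finite index.

T.~Hosaka \cite{Ho}, extending \cite{K} and \cite{BMMN}, showed that isomorphic Coxeter groups with two-dimensional Davis-Vinberg complexes have diagrams with the same number of vertices and the same edge-labels, counted with multiplicity. Recently E.~Fioravanti \cite{Fi} completed the solution of the isomorphism problem for all Coxeter groups. Commensurability is a much coarser relation.

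\begin{Example}\label{ex1}
Suppose that $m(s,t)$ is even or infinite for all $t\ne s$. The kernel of the homomorphism $W\to\Z/2$ which is non-trivial only on the generator $s$ is a reflection subgroup of index two. Its diagram is usually larger than that of $W$. More generally, any two reflection subgroups of finite index in one Coxeter group are commensurable.
\end{Example}

\begin{Example}\label{ex2}
The triangle groups of types $(2,3,7)$ and $(2,3,8)$ are commensurable, since both contain closed surface groups. They do not lie with finite index in a common group, because the first has the least covolume among lattices in $\Isom(\HH^2)$ and has no element of order $8$.
\end{Example}

\begin{Problem}[cf.\ \cite{CrP}, \cite{DST}]
Which pairs of Coxeter diagrams define commensurable groups?
\end{Problem}

Answers are known for special families. These include hyperbolic simplex groups (\cite{JKRT}), some right-angled groups which split over two-ended subgroups (\cite{CrP}, \cite{DST}), and groups acting on Fuchsian buildings (\cite{BX}, \cite{Sh}). We solve the problem for the following class.

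\begin{Definition}\label{def:adm}
A Coxeter system $(W,S)$ is \emph{admissible} if
\begin{enumerate}
\item $W$ is infinite and word hyperbolic,
\item the boundary $\partial W$ is connected and has no local cut points, and
\item for each $s\in S$, the set $\partial W\setminus\Fix(s)$ is dense in $\partial W$ and has exactly two components.
\end{enumerate}
It is \emph{arithmetic} if $W$ is isomorphic to a cocompact arithmetic reflection group of a real hyperbolic space $\HH^d$.
\end{Definition}

\begin{Remark}
These conditions can be checked on diagrams. For (1) there is Moussong's criterion (see \cite{D}). Condition (2) says that $W$ is not virtually a surface group and does not split over a finite or two-ended subgroup (\cite{Bow1}). Such a splitting exists only if the diagram is separated by some $T$ with $W_T$ finite or two-ended (\cite{MT}). Given (1) and (2), condition (3) holds if $(W,S)$ is \emph{bipolar} in the sense of P.-E.~Caprace and P.~Przytycki (Lemma~\ref{lem:bip}), and they characterize the bipolar diagrams in \cite{CP}. For instance, an irreducible system satisfying (1) is admissible if
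\begin{enumerate}
\item[(a)] $|S|\ge4$ and every $m(s,t)$ is finite,
\item[(b)] $W$ is a virtual Poincar\'e duality group of dimension at least $3$, or
\item[(c)] $\dim\Sigma(W,S)=2$, the diagram is $3$-connected with at least four vertices, and it is not separated by any set consisting of a generator and all generators commuting with it.
\end{enumerate}
\end{Remark}

Section~2 collects basic facts on boundaries. Sections~3 and~4 contain lemmas on commensurations and on reflections. In Section~5 we prove the following theorem.

\begin{Thm}\label{thm1}
Let $(W,S)$ be an admissible Coxeter system which is not arithmetic. Then there is an admissible Coxeter system $(W_0,S_0)$ with the following properties.
\begin{enumerate}
\item If $(W',S')$ is admissible and $W'$ is commensurable with $W$, then $W'$ embeds in $W_0$ as a subgroup of finite index, in such a way that $S'$ consists of reflections.
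\item $\Comm(W)$ is isomorphic to the commensurator of $W_0$ in $\Aut\Sigma(W_0,S_0)$.
\item Let $\Gamma_0$ be the diagram of $(W_0,S_0)$. If no non-trivial automorphism of $\Gamma_0$ fixes a vertex together with all its neighbours, then $\Comm(W)\cong W_0\rtimes\Aut(\Gamma_0)$.
\end{enumerate}
The group $W_0$ is determined up to isomorphism by {\rm(1)}.
\end{Thm}

So, apart from arithmetic groups, Example~\ref{ex1} describes the only way in which admissible groups can be commensurable. We also bound $W_0$ effectively in terms of $W$, and obtain the following classification.

\begin{Thm}\label{thm2}
Let $(W,S)$ and $(W',S')$ be admissible. Then $W$ and $W'$ are commensurable if and only if
\begin{enumerate}
\item they are isomorphic to reflection subgroups of finite index in one Coxeter group, or
\item they are arithmetic reflection groups of the same $\HH^d$, and are commensurable up to conjugation in $\Isom(\HH^d)$.
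\end{enumerate}
There is an algorithm which decides this from the two diagrams.
\end{Thm}

The method also gives a common covering theorem.

\begin{Cor}\label{cor3}
Let $(W,S)$ and $(W',S')$ be admissible, and suppose that $W$ and $W'$ act properly and cocompactly by isometries on the same proper geodesic space. Then they are commensurable, or both are cocompact reflection groups of the same $\HH^d$.
\end{Cor}

By Example~\ref{ex2}, local cut points cannot be allowed in Theorems~\ref{thm1} and~\ref{thm2}. We do not settle the Problem for systems which are not admissible.

The proof has two steps. First we place $\Comm(W)$ in a locally compact group $L$ in which $W$ is cocompact (Proposition~\ref{prop:L}). This is a uniform version of the estimate on average obtained by N.~Lazarovich, S.~Krishna and M.~Mj \cite{LKM}; see their Conjecture~1.1. It serves here only as a tool, and we give a full proof because the averaged form is not enough for us. That proof combines the idea of bounded area for triangles, as in \cite{L}, with an energy of Besov type (cf.\ \cite{BP}) and couplings as in \cite{Fu}.

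The main step (Proposition~\ref{prop:main}) shows that if $L$ is totally disconnected, then the walls of all its reflections form the wall system of one Coxeter group. Groups generated by separating reflections of a graph or manifold are classical (see \cite{D}, and \cite{Mar} for finite mirror graphs). Our reflections, however, separate only the boundary, where no chamber is visible, and several of them may share a wall. We find a chamber by maximizing the mass of a Patterson--Sullivan measure over the vertices of Sageev's cube complex \cite{Sa}. The maximum is analysed by polarization, a device borrowed from the theory of symmetrization (\cite{BT}).

\section{Basics on hyperbolic groups and their boundaries}

Let $G$ be a non-elementary hyperbolic group, and let $M=\partial G$ carry a visual metric $\rho$ of diameter $1$ with parameter $\varepsilon$. We write $B(a,r)$ for a closed ball and $A(a,r,R)=\{x:r\le\rho(a,x)\le R\}$. The group $\Homeo(M)$ has the uniform topology. A \emph{triple} consists of three distinct points, and it is \emph{$\delta$-separated} if their distances are at least $\delta$. The letters $c$ and $C$ denote positive constants depending only on $G$ and $\rho$. We use the following known facts.

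\begin{enumerate}
\item[(B1)] $G$ acts minimally on $M$, and properly and cocompactly on triples. Let $L\subset\Homeo(M)$ be a closed subgroup acting properly on triples. Then a sequence in $L$ without convergent subsequences has a subsequence $l_n$ such that, for some $a,b\in M$, we have $l_n\to a$ locally uniformly off $b$ and $l_n^{-1}\to b$ locally uniformly off $a$ (\cite{Bow2}).
\item[(B2)] For $a\in M$ and $0<r\le1$ there is $g\in G$ such that $gB(a,r)\supset B(ga,c)$ and $c\rho(x,y)\le r\rho(gx,gy)\le C\rho(x,y)$ on $B(a,r)$. One takes $g^{-1}$ on a ray to $a$, at distance $\varepsilon^{-1}\log(1/r)$ from $1$.
\item[(B3)] Let $G$ act properly and cocompactly on a connected locally finite graph with growth exponent $h$. The series $\sum_y e^{-sd(o,y)}$ over its vertices diverges at $s=h$. Every weak limit, as $s\downarrow h$, of the normalized measures $\sum_y e^{-sd(o,y)}\delta_y$ is an Ahlfors regular measure on $M$ for a visual metric of this graph (\cite{Co}).
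\item[(B4)] If $M$ is connected and has no local cut points, there is $\kappa\ge1$ with the following properties. Any $x,y\in M$ lie in a continuum of diameter at most $\kappa\rho(x,y)$. Any two points of $A(a,r,2r)$ are joined by an arc in $A(a,r/\kappa,2\kappa r)$ (\cite{Mac}, proof of Corollary~1.2).
\end{enumerate}

\begin{Theorem}[\cite{L}]\label{thm:index}
Isomorphic subgroups of finite index in $G$ have the same index.
\end{Theorem}

\begin{Theorem}[\cite{MMS}, {\cite[Section~5]{CCMT}}]\label{thm:dich}
A non-amenable hyperbolic locally compact group, modulo its largest compact normal subgroup, is either totally disconnected or a virtually connected adjoint simple Lie group of rank one.
\end{Theorem}

\begin{Lemma}\label{lem:basic}
Let $W$ be a non-elementary hyperbolic Coxeter group, and let $H^\pm$ be the half-spaces of a reflection $t$ in the Cayley graph. Then $\Fix(t)=\partial H^+\cap\partial H^-$, and $t$ interchanges the open sets $\partial H^\pm\setminus\Fix(t)$. If $(W,S)$ is admissible, then it is irreducible, $W$ acts faithfully on $\partial W$, and distinct reflections have distinct fixed sets.
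\end{Lemma}

\begin{proof}
A point of $\partial H^+\cap\partial H^-$ is a limit of geodesics from $H^+$ to $H^-$, hence of edges inverted by $t$. So it is fixed. All other points are moved, because $tH^+=H^-$.

Let $(W,S)$ be admissible. A finite normal subgroup acts trivially on $\partial W$, so it contains no reflection. The smallest parabolic subgroup containing the kernel of the action is finite and normal, hence trivial. There is no finite factor for the same reason, so hyperbolicity gives irreducibility.

Let $t\ne t'$ be reflections. By Baire's theorem, some $a\in\partial W$ is fixed by no reflection and is not a limit point of $\langle t,t'\rangle$. All vertices near $a$ lie in one of the regions cut out by the walls of $\langle t,t'\rangle$. This group permutes the regions transitively, so each contains a neighbourhood of a boundary point. Hence $t$ and $t'$ divide $\partial W$ differently.
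\end{proof}

A \emph{pole} of a wall in the Cayley graph is a nested sequence of components of the complements of its $R$-neighbourhoods, $R=1,2,\dots$. The system is \emph{bipolar} if each wall has exactly two poles (\cite{CP}).

\begin{Lemma}\label{lem:bip}
A bipolar system satisfying {\rm(1)} and {\rm(2)} of Definition~\ref{def:adm} is admissible.
\end{Lemma}

\begin{proof}
The centralizer $H$ of $s$ acts cocompactly on the wall, so it is quasiconvex with limit set $\Fix(s)$. It has infinite index because there is a pole. Hence $\Fix(s)$ is nowhere dense.

Let $x$ be a vertex at distance at least $R$ from $H$, and let $g\in H$ be nearest to it. Let $\xi(x)$ be the end of a ray from $g$ passing within bounded distance of $x$. In the metric $\rho(g^{-1}\cdot,g^{-1}\cdot)$, the point $\xi(x)$ is at distance at least $c$ from $\Fix(s)$. All possible choices of $\xi$ for $x$ and its neighbours lie within $Ce^{-\varepsilon R}$ of it. For large $R$, they lie in one component of $\partial W\setminus\Fix(s)$ by (B4). So each pole determines a component, and a ray ending in a given component defines a pole which determines that component. There are thus at most two components, and at least two by Lemma~\ref{lem:basic}.
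\end{proof}

\section{Lemmas on commensurations}

In this section $G$ acts faithfully on $M$, and $M$ is connected without local cut points. Let $\Lambda$ be the commensurator of $G$ in $\Homeo(M)$. An isomorphism between subgroups of finite index is conjugation by its boundary map. A homeomorphism centralizing a subgroup of finite index fixes the dense set of attracting fixed points. Hence $\Lambda\cong\Comm(G)$, and in particular $\Lambda$ is countable.

\begin{Proposition}\label{prop:L}
The closure of $\Lambda$ in $\Homeo(M)$ acts properly on triples.
\end{Proposition}

Fix an Ahlfors $Q$-regular probability measure $\nu$ on $M$ and a large number $p$. For $t\in M^3$, let $\theta(t)$ be the smallest of the three mutual distances multiplied by the $(p-1)$-st power of the largest. For a continuous map $\phi:M\to M$ put
\[
\bar\theta(\phi)=\int\theta(\phi t)\,d\nu^3(t),\qquad E(\phi)=\sum_{g\in G}\bar\theta(\phi g).
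\]
For a homeomorphism $\phi$ put also
\[
E'(\phi)=\sum_{g\in G}\bar\theta(\phi g)\,E\big((\phi g)^{-1}\big).
\]
Both $E$ and $E'$ are functions on $\Homeo(M)/G$, and $E$ is lower semicontinuous.

\begin{Lemma}\label{lem:sum}
If $p$ is large, there is $C_0$ such that $\sum_g\theta(gt)\le C_0$ for all $t\in M^3$. Hence $\sum_g\bar\theta(g\phi)\le C_0$ for all $\phi$.
\end{Lemma}

\begin{proof}
We may assume that $t$ is a triple, and join its points by a coarse tripod in the Cayley graph. Suppose that $g^{-1}$ is at distance $k$ from the tripod, and that a nearest point is at distance $l$ from the centre. Then all distances in $gt$ are at most $Ce^{-\varepsilon k}$, and the smallest is at most $Ce^{-\varepsilon(k+l)}$. There are at most $C^{k+1}$ such $g$. The sum over $k$ and $l$ converges for large $p$.
\end{proof}

From now on $p$ is fixed, and constants may depend on it.

\begin{Lemma}\label{lem:cap}
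Let $\phi\in\Homeo(M)$. Let $A_1,A_2$ be connected sets, each meeting both $B(\xi,r)$ and $M\setminus B(\xi,R)$. If $\rho(\phi A_1,\phi A_2)\ge\eta$, then
\[
E(\phi)\ge c\,\eta^p\big(\log(R/r)-C\big).
\]
\end{Lemma}

\begin{proof}
We may assume $E(\phi)<\infty$. Write $\Psi(a,b)=\rho(\phi a,\phi b)^p$.

\emph{Step 1: nets.} The measure $\nu$ is comparable to Hausdorff measure. So (B2) gives
\begin{equation}\label{eq:besov}
E(\phi)\ge c\int\theta(\phi t)(\diam t)^{-3Q}\,d\nu^3(t).
\end{equation}
By \cite{Ch}, for some $\lambda\in(0,1)$ and $r_j=r_0\lambda^j$ with $r_0\ge1$, there are nested finite partitions of $M$, up to a null set, whose $j$-th member has pieces of diameter at most $r_j$ and measure at least $cr_j^Q$. Choose a sequence of independent $\nu$-random points. Let $N_j$ consist of the first point of the sequence in each piece of level $j$. Then $N_j\subset N_{j+1}$, and each $y\in M$ is within $r_j$ of some $\pi_jy\in N_j$. A ball of radius comparable to $r_j$ contains boundedly many points of $N_j$.

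A \emph{link of level $j$} is a pair in $N_j$ at distance at most $3r_j/\lambda$. Put $\kappa_1=3\kappa/\lambda+1$, and let $\mathcal T_j$ be the set of triples in $N_j$ of diameter at most $2\kappa_1r_j/\lambda$. For $Y\subset M$ define
\[
e(Y)=\sum_j\ \sum_{t\in\mathcal T_j,\ t\subset Y}\theta(\phi t).
\]
The points chosen in distinct pieces of one level are independent and uniformly distributed in those pieces. By \eqref{eq:besov}, the expectation of $e(M)$ is at most $CE(\phi)$. We fix nets with $e(M)\le CE(\phi)$.

\emph{Step 2: links.} Let $\kappa_2=\kappa_1/(1-\lambda)$. We claim that every link $(a,b)$ of level $j$ satisfies
\begin{equation}\label{eq:link}
\Psi(a,b)\le p\,e\big(B(a,\kappa_2r_j)\big).
\end{equation}
By (B4), there is a chain $a=x_0,\dots,x_n=b$ of distinct points in $B(a,\kappa_1r_j)$ whose steps are links of level $j+1$. The triangle inequality and the mean value theorem give, for any three points,
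\[
\Psi(x,z)\le\max\{\Psi(x,y),\Psi(y,z)\}+p\,\theta(\phi x,\phi y,\phi z).
\]
Therefore
\[
\Psi(a,b)\le\max_i\Psi(x_i,x_{i+1})+p\sum_{0<i<n}\theta(\phi a,\phi x_i,\phi x_{i+1}),
\]
and these triples belong to $\mathcal T_{j+1}$. Repeat the argument with a link realizing the maximum. The maximum tends to $0$ by uniform continuity, which proves \eqref{eq:link}.

\emph{Step 3: connected sets.} Let $A$ be connected, $y_0\in A$ and $A\not\subset B(y_0,r_j)$. Put $e_0=e(B(y_0,(\kappa_2+3)r_j))$. We claim that some $y\in A\cap B(y_0,r_j)$ satisfies
\begin{equation}\label{eq:set}
\Psi(y,\pi_jy)\le Ce_0.
\end{equation}
Call a link of level $i>j$ in $B(y_0,3r_j)$ \emph{bad} if its $\Psi$-value exceeds $H\lambda^{(i-j)/2}e_0$. By \eqref{eq:link} and bounded overlap, there are at most $CH^{-1}\lambda^{-(i-j)/2}$ bad links of level $i$. If $(\pi_{i-1}y,\pi_iy)$ is a given link, then $\rho(y_0,y)$ lies in a given interval of length $2r_i$. For a large constant $H$, the intervals of all bad links have total length less than $r_j$. The function $\rho(y_0,\cdot)$ takes every value in $[0,r_j]$ on $A$. So there is $y\in A\cap B(y_0,r_j)$ for which no link $(\pi_{i-1}y,\pi_iy)$ with $i>j$ is bad. Summing a geometric series gives \eqref{eq:set}.

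\emph{Step 4: annuli.} Let $r\le s\le R/2$, and take $r_j$ comparable to a sufficiently small constant multiple of $s$. Apply Step~3 to $A_1$ and $A_2$, at points at distance $3s/2$ from $\xi$. We get $y_1,y_2\in A(\xi,s,2s)$. Following an arc given by (B4), join $\pi_jy_1$ to $\pi_jy_2$ by boundedly many links of level $j$. Then \eqref{eq:link} and \eqref{eq:set} give
\[
\eta^p\le C\,e\big(A(\xi,s/(2\kappa),4\kappa s)\big).
\]
Add these inequalities over a family of disjoint annuli.
\end{proof}

\begin{Lemma}\label{lem:cpt}
Let $R,\delta>0$.
\begin{enumerate}
\item The homeomorphisms with $E\le R$ which send some $\delta$-separated triple to a $\delta$-separated triple form an equicontinuous family.
\item The set $\{E\le R,\ E'\le R\}$ is relatively compact in $\Homeo(M)/G$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Otherwise there are $\phi_n$ in the family and $x_n,y_n\to\xi$ with $\phi_nx_n\to x'$ and $\phi_ny_n\to y'\ne x'$. After passing to a subsequence, two points $a_n,b_n$ of the given triples stay away from $\xi$, and $\phi_na_n\to a'$, $\phi_nb_n\to b'\ne a'$.

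The space $M$ is a Peano continuum without cut points. So there are two disjoint arcs, possibly degenerate, from $\{x',y'\}$ to $\{a',b'\}$. This is \cite{Wh} if the pairs are disjoint, and it is clear otherwise. Enlarge the arcs to connected neighbourhoods at positive distance. Lemma~\ref{lem:cap}, applied to their preimages, gives $E(\phi_n)\to\infty$, a contradiction.

(2) Fix a triple $t_0$. By (B1) there is $\delta_0$ such that $t_0$ is $\delta_0$-separated and every coset has a representative $\phi$ with $\phi^{-1}t_0$ also $\delta_0$-separated. By (1), the representatives with $E\le R$ lie in a compact set of continuous surjections. On this set $\bar\theta$ is continuous and positive, so it is at least some $\delta_1>0$. If also $E'(\phi)\le R$, then $E(\phi^{-1})\le R/\delta_1$. So the inverses are equicontinuous as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:L}]
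Let $L$ be the closure of $\Lambda$ and let $Z=L/G$, a Polish space. For $\phi\in\Lambda$, the double coset $\Omega=G\phi G$ contains the same number $N$ of left and of right cosets, by Theorem~\ref{thm:index}. Lemma~\ref{lem:sum} gives
\begin{gather*}
\sum_{\psi\in\Omega/G}E(\psi)=\sum_{\psi\in\Omega}\bar\theta(\psi)\le NC_0,\\
\sum_{\psi\in\Omega/G}E'(\psi)=\sum_{\psi\in\Omega}\bar\theta(\psi)E(\psi^{-1})\le C_0\sum_{\psi\in G\backslash\Omega}E(\psi^{-1})\le NC_0^2.
\end{gather*}
Let $\mathcal P$ be the set of $G$-invariant probability measures on $\Lambda/G$. They are convex combinations of uniform measures on the sets $\Omega/G$. So they satisfy $\int E\le C_0$ and $\int E'\le C_0^2$, and $\mathcal P$ is tight in $Z$ by Lemma~\ref{lem:cpt}(2).

For $G$-invariant probability measures on $Z$ put $\alpha*\beta=\int l\beta\,d\alpha(lG)$. This operation is associative, is separately continuous and preserves $\mathcal P$. Choose $\mu\in\mathcal P$ charging every point of $\Lambda/G$. Let $\tau$ be a limit point of the measures $\frac1n\sum_{k=1}^n\mu^{*k}$. Then $\mu*\tau=\tau*\mu=\tau$ and $\int E\,d\tau\le C_0$.

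We show that $\tau$ is $L$-invariant. For a bounded continuous function $f$ on $Z$, put $\hat f(lG)=\int f(lz)\,d\tau(z)$. Since $\mu*\tau=\tau$, we have $\int\hat f(lz)\,d\mu(z)=\hat f(lG)$. Hence
\[
\iint\big(\hat f(lz)-\hat f(lG)\big)^2d\mu(z)\,d\tau(lG)=\int\hat f^2\,d(\tau*\mu)-\int\hat f^2\,d\tau=0.
\]
So for some $l$ the continuous function $\hat f$ is constant on the dense set $l\Lambda/G$. Thus $\hat f$ is constant, as required.

Now suppose that each $l_n\in L$ sends some $\delta$-separated triple to a $\delta$-separated triple. We have $\int E(l_nz)\,d\tau(z)\le C_0$. By Fatou's lemma, there is $\psi\in L$ such that $E(l_n\psi)$ is bounded along a subsequence. By Lemma~\ref{lem:cpt}(1), the maps $l_n\psi$, and hence the maps $l_n$, are equicontinuous along it. The same argument applies to the inverses. So a subsequence of $l_n$ converges in $L$.
\end{proof}

\section{Lemmas on reflections}

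In this section $(W,S)$ is admissible and $M=\partial W$. We fix a closed, totally disconnected subgroup $L\subset\Homeo(M)$ which contains $W$ and acts properly on triples. It is locally compact, so it has arbitrarily small compact open subgroups. An \emph{admissible subgroup} of $L$ is the group $W'$ of an admissible system $(W',S')$, embedded in $L$ by means of a homeomorphism $\partial W'\to M$.

\begin{Proposition}\label{prop:main}
There are an admissible system $(W_0,S_0)$ and an action of $L$ on a cell complex $\Sigma$ with the following property. For each admissible subgroup $W'$ of $L$, there is an isomorphism $\Sigma\cong\Sigma(W_0,S_0)$ which identifies $W'$ with a subgroup of finite index in $W_0$, and $S'$ with a set of reflections.
\end{Proposition}

\begin{Definition}
An involution $r\in L$ is a \emph{reflection of $L$} if $M\setminus\Fix(r)$ is dense and has exactly two components, which $r$ interchanges. We call $\Fix(r)$ a \emph{wall}, and the components its \emph{sides} or \emph{half-spaces}. If $U$ is one side, $U^*$ denotes the other.
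\end{Definition}

Reflections of admissible subgroups are reflections of $L$, by Lemma~\ref{lem:basic}. A wall is the frontier of each of its sides. No wall is properly contained in another. Indeed, if $\Pi\subset\Pi'$, then the two sides of $\Pi'$ lie in different sides of $\Pi$, so their common frontier $\Pi'$ lies in $\Pi$.

\begin{Lemma}\label{lem:open}
Every involution $r\in L$ has a neighbourhood in which all reflections have the same wall. Hence half-spaces have open stabilizers.
\end{Lemma}

\begin{proof}
Take a small connected open set around a point moved by $r$, and a small compact open subgroup $K$ normalized by $r$. The union $B$ of the $K$-translates of this set is connected, $K$-invariant and disjoint from $rB$. The set $Z=\{x:x\in Krx\}$ is closed, $K$-invariant and disjoint from $B$. Let $O$ be the component of $M\setminus Z$ containing $B$. It is open and $K$-invariant.

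Let $t\in Kr$ be a reflection. Since $\Fix(t)\subset Z$, the set $O$ lies in a side $U$ of $t$, and $rO=tO\subset U^*$. A frontier point of $O$ lies in $Z$, so it is fixed by an element of $Kr$. It therefore lies in the closure of $rO$, and so not in $U$. As $U$ is connected, $U=O$. This does not depend on $t$. For the last assertion, conjugate a reflection by elements near $1$.
\end{proof}

Let $r,t$ be reflections with different walls, and let $D=\langle r,t\rangle$. The elements of $D\setminus\langle rt\rangle$ are reflections. Let $\Delta$ be the set of their walls. The group $D$ is either relatively compact, or infinite and discrete. In the first case $\Delta$ is finite by Lemma~\ref{lem:open}, and we put $\Omega=M$. In the second case $D$ has at most two limit points and acts properly discontinuously on their complement, which we call $\Omega$. A \emph{sector} is a class of points of $\Omega\setminus\bigcup\Delta$ which are not separated by any wall in $\Delta$.

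\begin{Lemma}\label{lem:dih}
The group $D$ acts on its sectors through a Coxeter group $\bar D$ of rank two. The sectors are the vertices of the Cayley graph of $\bar D$, the walls in $\Delta$ correspond bijectively to the walls of this graph, and each reflection acts as the reflection in its wall.
\end{Lemma}

\begin{proof}
Join two sectors if exactly one wall of $\Delta$ separates them and every reflection of $D$ with that wall interchanges them. We first show that this graph $\Gamma$ is connected, using induction on $|\Delta|$ when $\Delta$ is finite.

For $x\in\Omega$ let $\Delta_x$ be the set of walls in $\Delta$ through $x$, and let $D_x$ be generated by the reflections of $D$ fixing $x$. The set $\Omega_0=\{x\in\Omega:\Delta_x\ne\Delta\}$ is connected. In the discrete case it equals $\Omega$, and $|\Delta_x|\le1$. In the other case it contains both sides of $t$ and a point of $\Fix(t)\setminus\Fix(r)$.

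For $x\in\Omega_0$, let $\Gamma_x$ be the set of sectors which no wall of $\Delta\setminus\Delta_x$ separates from $x$. It is non-empty and $D_x$-invariant. If $|\Delta_x|\le1$, it is a vertex or an edge of $\Gamma$. Otherwise $D_x$ is generated by two reflections with different walls, and the lemma holds for $D_x$ by induction. Then $\Gamma_x$ injects equivariantly into the set of sectors of $D_x$. So it maps onto that set and spans a connected subgraph. For $y$ near $x$ we have $\Gamma_y\subset\Gamma_x$. As $\Omega_0$ is connected, so is $\Gamma$.

It follows that $D$ is transitive on sectors. No reflection fixes a sector. So a stabilizer lies in $\langle rt\rangle$ and is normal in $D$, and the quotient $\bar D$ by it acts simply transitively. Thus $\Gamma$ is a Cayley graph of $\bar D$, and two reflections have the same image in $\bar D$ exactly when they have the same wall. A path crossing no wall twice is geodesic, while a path crossing a wall twice can be shortened by deleting two letters. So the deletion condition holds, and $\bar D$ is a Coxeter group (see \cite{D}). It is generated by two distinct reflections, so it has rank two.
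\end{proof}

Let $r$ be a reflection and $V$ a half-space with $rV\ne V$. By Lemma~\ref{lem:dih}, the open set $V\setminus\overline{rV}$ is non-empty and lies in one side $U$ of $r$. We then say that $V$ \emph{leans towards} $U$, with respect to $r$. In this case $rV^*$ also leans towards $U$, whereas $rV$ leans towards $U^*$. Note that $U$ leans towards itself.

\begin{Lemma}\label{lem:fin}
For each $\delta>0$, only finitely many walls have both sides of diameter at least $\delta$.
\end{Lemma}

\begin{proof}
Suppose that the reflections $r_n$ have distinct walls of this kind. If they have no convergent subsequence, apply (B1). The two points given there are one point $a$, because $r_n=r_n^{-1}$. Choose a continuum in $M\setminus\{a\}$ containing $M\setminus B(a,\delta/3)$. For large $n$ it is moved off itself by $r_n$, so it lies in one side. The other side then has diameter less than $\delta$, a contradiction.

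So we may assume that $r_n$ converges, and by Lemma~\ref{lem:open} the limit is $1$. For large $n$, $r_n$ preserves both sides of every $s\in S$. By Lemma~\ref{lem:dih}, each $s$ then preserves $\Fix(r_n)$. This contradicts the minimality of the action of $W$.
\end{proof}

An \emph{orientation} is a set $o$ of half-spaces which contains exactly one side of each wall, and whose members have diameters bounded away from $0$. By Lemma~\ref{lem:fin}, only finitely many orientations satisfy a given lower bound, and two orientations differ on a finite number $d(o,o')$ of walls. The group $L$ permutes the orientations and preserves $d$. Let $X$ be the set of orientations whose members intersect pairwise. It is not empty: given three points on no wall, take the sides containing at least two of them. Join two elements of $X$ if they are at distance $1$.

\begin{Lemma}\label{lem:X}
The graph $X$ is connected and locally finite, and its path metric is $d$. Every admissible subgroup acts on it properly and cocompactly. If $y\in X$ converges to $a\in\partial X=M$ and $a\in U$, then eventually $U\in y$.
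\end{Lemma}

\begin{proof}
For $o\neq o'$ in $X$, replacing a minimal member $V$ of $o\setminus o'$ by $V^*$ gives an element of $X$. This proves the assertions on connectedness and on $d$.

It suffices to treat the admissible subgroup $W$. Given $o\in X$, let $\delta$ be the infimum of the diameters of its members. Choose $\xi\in U\in o$ with $\diam U\le2\delta$. Every $V\in o$ is connected and meets $U$, so $V\cap B(\xi,3\delta)$ has diameter at least $\delta$. By (B2), all members of some translate of $o$ have diameter at least $c$. Hence there are finitely many orbits.

Consider the half-spaces of the Cayley graph of $W$ which contain $1$. The complementary half-spaces are convex and leave every ball around $1$, so the diameters of their boundaries tend to $0$. Hence $o$ makes the same choice as the vertex $1$ on all but finitely many walls of $W$. By Lemma~\ref{lem:basic}, $d(o,wo)\ge\ell(w)-k$ for some $k$ independent of $w$. So the action is proper and balls in $X$ are finite.

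Finally, if $w\to a\in U$, then $\diam w^{-1}U^*\to0$. So eventually $w^{-1}U^*\notin o$, that is, $U\in wo$.
\end{proof}

\begin{Definition}
A vertex $o\in X$ is a \emph{chamber} if the following holds for every reflection $r$: each $V\in o\setminus ro$ leans towards the side of $r$ which belongs to $o$.
\end{Definition}

The group $L$ permutes the chambers. The next lemma is the key point.

\begin{Lemma}\label{lem:exist}
Chambers exist.
\end{Lemma}

\begin{proof}
Fix $o_0\in X$. Let $h>0$ and $\mu$ be the exponent and a limit measure given by (B3) for $X$, along a sequence $s_n\downarrow h$. The measure $\mu$ has full support, and we claim that it gives measure zero to each wall. By Lemma~\ref{lem:fin}, for each $c>0$ there is $c'>0$ such that every ball of radius $c$ contains a ball of radius $c'$ missing any prescribed wall. By (B2) the same holds proportionally at all scales. So walls are porous, and porous sets are null for an Ahlfors regular measure.

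For any orientation $o$, not necessarily in $X$, define
\[
\Phi(o)=\lim_n\frac{\sum_{y\in X}e^{-s_nd(o,y)}}{\sum_{y\in X}e^{-s_nd(o_0,y)}}=\int e^{-h\beta_o(a)}\,d\mu(a).
\]
Here $\beta_o(a)$ is the limit of $d(o,y)-d(o_0,y)$ as $y\to a$. It exists, by Lemma~\ref{lem:X}, when $a$ is on no wall. The first expression shows that $\Phi$ is $L$-invariant. Suppose that $o'$ arises from $o$ by reversing the members of a finite set $F\subset o$. Then, almost everywhere,
\[
\beta_{o'}=\beta_o+\gamma_F,\qquad\text{where }\ \gamma_F=\sum_{V\in F}(2\cdot1_V-1).
\]

We show that $\Phi$ attains its maximum on $X$. Suppose that $o$ contains disjoint half-spaces $V$ and $V'$. Then $\gamma_{\{V,V'\}}\le0$, with strict inequality on the non-empty open set $V^*\cap V'^*$. So reversing both increases $\Phi$. It also preserves any lower bound on diameters, since $V^*\supset V'$ and $V'^*\supset V$. After finitely many such steps we arrive in $X$. As $X$ has finitely many orbits, some $o\in X$ maximizes $\Phi$ among all orientations.

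We claim that this $o$ is a chamber. Let $r$ be a reflection with side $U\in o$. Write $o\setminus ro=F\sqcup F'$, where the members of $F$ lean towards $U$ and those of $F'$ towards $U^*$. Then $U\in F$. Both sets are invariant under $V\mapsto rV^*$, so
\[
\gamma_F=\sum_{V\in F}(1_V-1_{rV}),\qquad\gamma_{F'}=\sum_{V\in F'}(1_V-1_{rV}).
\]
Hence $\gamma_F\ge1$ and $\gamma_{F'}\le0$ on $U$, while $\gamma_F\le-1$ and $\gamma_{F'}\ge0$ on $U^*$. If $F'\neq\emptyset$, then $\gamma_{F'}$ is non-zero on a set of positive measure.

Let $o'$ arise from $o$ by reversing $F'$. Then $ro$ arises from $o$ by reversing $F\cup F'$, and $ro'$ by reversing $F$. With $q=e^{-h}$ we obtain
\begin{align*}
2\Phi(o')-2\Phi(o)&=\Phi(o')+\Phi(ro')-\Phi(o)-\Phi(ro)\\
&=\int(q^{\gamma_{F'}}-1)(1-q^{\gamma_F})\,q^{\beta_o}\,d\mu.
\end{align*}
The integrand is non-negative, and the integral is positive unless $F'=\emptyset$. By maximality, $F'=\emptyset$.
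\end{proof}

Let $Y$ be the subgraph of $X$ spanned by the chambers.

\begin{Lemma}\label{lem:Y}
Let $o,o'$ be chambers and $r$ a reflection.
\begin{enumerate}
\item If $o$ and $o'$ contain the same side of $r$, then $d(o',ro)>d(o',o)$.
\item If $o$ and $o'$ differ only on the wall of $r$, then $ro=o'$.
\item For $D$ as in Lemma~\ref{lem:dih}, the sides which $o$ chooses for the walls of $D$ are the sides containing one sector.
\item $Y$ is connected, and its path metric is $d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $U$ be the common side. Using the involution $V\mapsto rV^*$ as above, we get
\[
d(o',ro)-d(o',o)=\sum_{V\in o\setminus ro}\big(1_{o'}(V)-1_{o'}(rV)\big).
\]
A negative term would give $rV\in o'\setminus ro'$. Then both $V$ and $rV$ would lean towards $U$, which is impossible. The term for $V=U$ is $1$.

(2) By (1), $d(o',ro)<d(o',o)=1$.

(3) Suppose that $\bar D$ is finite. Identify the half-spaces of $D$ with the unit roots in the Euclidean plane. Then $V$ leans towards $U$ exactly when $(V,U)>0$. Let $o_D$ be the set of roots in $o$, and let $v$ be their sum. Take $U\in o_D$, with reflection $t\in D$. The $t$-invariant set $o_D\cap to_D$ contributes $0$ to $(v,U)$, and all other terms are positive. So $o_D=\{U:(v,U)>0\}$, which describes a sector.

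If $\bar D$ is infinite, its Cayley graph is a line, and $o$ points to a vertex or to an end. An end is impossible, since a reflection $t\in D$ interchanges the ends and $d(o,to)<\infty$.

(4) Let $o\ne o'$. Among the reflections whose walls separate $o$ from $o'$, choose $r$ with $d(o,ro)$ least. It suffices to show $d(o,ro)=1$, for then $ro$ is a neighbour of $o$ closer to $o'$.

Otherwise a second wall, of a reflection $t$, separates $o$ from $ro$. Let $D=\langle r,t\rangle$, and measure length in $\bar D$ from the sector of $o$. The image $\bar r$ has length at least $3$. The sector of $o'$ is different, so the wall of some simple reflection $\bar s$ separates $o$ from $o'$. In the Bruhat order of $\bar D$ we have $\bar s<\bar r$. So we can pass from $\bar r$ to $\bar s$ by a positive even number of left multiplications by reflections, each decreasing the length. Lift these reflections to $D$ and apply them to $r$. We obtain a reflection $s\in D$ with image $\bar s$. By (1), each step decreases the displacement of $o$. Thus $d(o,so)<d(o,ro)$, a contradiction.
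\end{proof}

We now describe the $2$-cells. Take two edges of $Y$ at a chamber $x$, and reflections $r_1,r_2$ in their walls. Let $D=\langle r_1,r_2\rangle$, and let $2m\le\infty$ be the order of $\bar D$. The path $x,\ r_1x,\ r_1r_2x,\dots$ crosses only walls of $D$. By Lemma~\ref{lem:Y}(3), the orbit $Dx$ is the set of all chambers which agree with $x$ on the other walls. It is a line or a cycle of length $2m$. In the second case we call it the \emph{polygon} of the two edges.

\begin{Lemma}\label{lem:poly}
Every reflection of $L$ whose wall crosses a polygon preserves that polygon. Hence $m$ and the polygon depend only on the two edges.
\end{Lemma}

\begin{proof}
A geodesic between vertices of the polygon crosses only walls of $D$, so it stays in the polygon. The given wall crosses two opposite edges, which are joined by two arcs of length $m-1$. Each arc is the only geodesic between its ends. The reflection inverts both edges by Lemma~\ref{lem:Y}(2), so it interchanges the arcs. Any other choice of $r_1,r_2$ therefore gives the same orbit of $x$.
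\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Fix a chamber $x_0$, and let $S_0$ be the finite set of edges of $Y$ at $x_0$. Let $(W_0,S_0)$ be the Coxeter system defined by the numbers $m$ of Lemma~\ref{lem:poly}. Let $W'$ be an admissible subgroup.

\emph{Step 1: folding.} We construct elements $f_x\in L$, for $x\in Y$, such that
\begin{itemize}
\item[$(*)$] $f_xx=x_0$, and for adjacent $x,y$ the element $f_x^{-1}f_y$ is a reflection interchanging $x$ and $y$.
\end{itemize}
For each $s\in S_0$ choose a reflection $r_s$ in its wall. The \emph{fold} along $s$ fixes the chambers on the side of $x_0$ and applies $r_s$ to the others. Perform these folds repeatedly in a fixed cyclic order. Every chamber other than $x_0$ is moved by some fold, and each move brings it closer to $x_0$, by Lemma~\ref{lem:Y}. So $x$ reaches $x_0$. Let $f_x$ be the product of the reflections which were applied to it. Two adjacent chambers receive the same reflections until a fold along their common wall identifies them, and they stay together afterwards. This gives $(*)$.

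\emph{Step 2: equivariance.} Call two chambers equivalent if no wall of $W'$ separates them, and let $P$ be the class of $x_0$. Let $S_1$ be the set of reflections of $W'$ whose walls cross an edge leaving $P$. Following paths in $Y$, we see that $\langle S_1\rangle$ is transitive on classes. It contains all reflections of $W'$, since these are determined by their walls. So $\langle S_1\rangle=W'$.

Suppose that $wP=P$ with $w\ne1$. A shortest word in $S_1$ for $w$ gives a closed sequence of classes. This sequence crosses some wall twice, so two letters can be deleted, a contradiction. Thus for each $x$ there is a unique $w_x\in W'$ with $w_xx\in P$. Put $g_x=f_{w_xx}\,w_x$. Then $g_{wx}=g_xw^{-1}$ for $w\in W'$.

The elements $g_x$ also satisfy $(*)$. If adjacent chambers $x,y$ are equivalent, then $w_x=w_y$ and we use Step~1. If not, then $y=rx$ for a reflection $r\in W'$, and $g_y=g_xr$.

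\emph{Step 3: labels.} Label each edge at $x$ by its image in $S_0$ under $g_x$. By $(*)$, the two ends of an edge give it the same label. The labelling is $W'$-invariant. The edges labelled $s$ and $t$ at $x$ span a polygon exactly when $m(s,t)<\infty$, and it has length $2m(s,t)$. By $(*)$ and Lemma~\ref{lem:poly}, the labels $s$ and $t$ alternate around it. So following labels from $x_0$ defines a covering map from the Cayley graph of $(W_0,S_0)$ onto $Y$.

We show, by induction on $d(x,z)$, that all geodesics from $x$ to $z$ spell the same element of $W_0$. Suppose that two of them start with different edges. The walls of both edges separate $x$ from $z$. By Lemma~\ref{lem:Y}(3), the associated group $\bar D$ is finite, and the sector of $z$ is opposite to that of $x$. So both halves of the polygon, from $x$ to the opposite vertex, extend by a common path to geodesics ending at $z$. The two halves spell the same element. Each extension shares its first edge with one of the given geodesics, so induction applies.

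The distances from $x_0$ to adjacent chambers differ by one. Hence the element spelled by geodesics from $x_0$ defines an inverse to the covering map. Thus $Y$ is the Cayley graph of $(W_0,S_0)$.

\emph{Step 4: conclusion.} The polygons are the $2$-cells of $\Sigma(W_0,S_0)$. They are intrinsic to the action of $L$, and they determine the higher cells. So we obtain a complex $\Sigma$, independent of $W'$, on which $L$ acts. The group $W'$ preserves labels, so it lies in $W_0$. Its reflections invert edges, so they are reflections of $W_0$. Its index is finite by Lemma~\ref{lem:X}.

In particular $W_0$ is hyperbolic with boundary $M$. The half-spaces of the Cayley graph $Y$ are the sets $\{x:U\in x\}$. By Lemma~\ref{lem:X}, such a set has boundary $\overline U$. Lemma~\ref{lem:basic} now shows that $(W_0,S_0)$ is admissible.
\end{proof}

\section{Proof of the main results}

\begin{Lemma}\label{lem:dich}
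Let $(W,S)$ be admissible. Let $L\subset\Homeo(\partial W)$ be a closed subgroup which contains $W$ and acts properly on triples. Then either $L$ is totally disconnected, or $L=\Isom(\HH^d)$ with $d\ge3$ and $W$ is a cocompact group generated by reflections in hyperplanes.
\end{Lemma}

\begin{proof}
The group $L$ is locally compact, and $W$ is cocompact in it by (B1). So $L$ is hyperbolic and non-amenable.

Let $K$ be a compact normal subgroup, $k\in K$ and $a\in\partial W$. Choose $g_n\in W$ converging to $a$ locally uniformly off some point $b$. We may assume that $k_n=g_n^{-1}kg_n$ converges. For suitable $x$ we get $ka=\lim kg_nx=\lim g_nk_nx=a$. So $K$ is trivial.

By Theorem~\ref{thm:dich}, $L$ is totally disconnected or has finite index in the isometry group of a symmetric space of rank one. In the second case the fixed set of each $s\in S$ separates the boundary sphere. So $s$ fixes a totally geodesic hypersurface, and the space is $\HH^d$. We have $d\ge3$ because there are no local cut points. As $s$ reverses orientation, $L$ is the full isometry group.
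\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\Lambda\cong\Comm(W)$ be as in Section~3, and let $L$ be its closure. Proposition~\ref{prop:L} allows us to apply Lemma~\ref{lem:dich}. If $L=\Isom(\HH^d)$, then the lattice $W$ has dense commensurator, and it is arithmetic by Margulis' theorem \cite{Marg}. So $L$ is totally disconnected. Let $(W_0,S_0)$ be given by Proposition~\ref{prop:main}.

(1) An isomorphism between subgroups of finite index identifies $\partial W'$ with $\partial W$. The group $W'$ then acts faithfully on $\partial W$ and commensurates $W$. So it is an admissible subgroup of $L$, and Proposition~\ref{prop:main} applies.

(2) The action of $\Lambda$ on $\Sigma(W_0,S_0)$ commensurates $W$, and hence $W_0$. Conversely, an automorphism which commensurates $W_0$ induces an element of $\Lambda$ on the boundary. Starting from $\phi\in\Lambda$, we recover $\phi$ in this way, since both maps induce the same commensuration. An automorphism acting trivially on the boundary preserves every half-space, so it is trivial. The two constructions are therefore mutually inverse.

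(3) Suppose that an automorphism fixes a vertex and all edges at it. Then it fixes the $2$-cells at this vertex. At the neighbour across the edge $s$, it induces an automorphism of $\Gamma_0$ fixing $s$ and all its neighbours. That automorphism is trivial by assumption, and by induction the whole complex is fixed. So $\Aut\Sigma(W_0,S_0)=W_0\rtimes\Aut(\Gamma_0)$, as in \cite{HP}. Now apply (2).

Finally, two admissible groups satisfying (1) embed in each other with finite index. By Theorem~\ref{thm:index}, both indices are $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
The image of the isometry group of the space in the homeomorphism group of its boundary is closed and acts properly on triples. It contains $W$ and $W'$. Apply Lemma~\ref{lem:dich} and Proposition~\ref{prop:main}.
\end{proof}

For the algorithm we need the following bounds. The first is due to A.~Felikson and P.~Tumarkin \cite{FT}.

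\begin{Lemma}\label{lem:bound}
Let $(W_0,S_0)$ be an irreducible hyperbolic Coxeter system. Let $W\subset W_0$ be a one-ended subgroup of finite index, with a Coxeter generating set $S$ consisting of $n$ reflections of $W_0$. Let $\omega$ be the largest order of a finite subgroup of $W$. Then
\begin{enumerate}
\item $|S_0|\le n$,
\item every finite label of $(W_0,S_0)$ is less than $3\omega(2^n+n+1)$, and
\item $S$ is conjugate into a ball of $W_0$ whose radius is computable from $n$ and the diagram of $(W_0,S_0)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use the geometric representation of $W_0$, with bilinear form $(\cdot,\cdot)$, and its Tits cone. By \cite{Dy}, the canonical generators of $W$ have positive roots $\beta_1,\dots,\beta_k$ with $k\le n$. The chambers on which all $\beta_i$ are positive form a fundamental domain $P$ for $W$, which is finite. Let $\mathcal K$ be the cone on which all $\beta_i\ge0$. The union of the closed chambers of $P$ is closed, and each of its boundary panels lies in the boundary of $\mathcal K$. A generic segment inside $\mathcal K$ cannot leave this union, so the union equals $\mathcal K$.

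A point on a line in $\mathcal K$ is fixed by $W$ and lies in the Tits cone. Its stabilizer is a parabolic subgroup of finite index. As $W_0$ is infinite and irreducible, this subgroup is $W_0$ and the point is $0$. So $\mathcal K$ contains no line, and the $\beta_i$ span the representation. This proves (1). Moreover, $\mathcal K$ is generated by at most $2^n$ rays.

(2) Let $6\le m=m(s,t)<\infty$ with $s,t\in S_0$. The polygon $\langle s,t\rangle$ passes through the base chamber, which lies in $P$. The walls of $W$ cut it into at most $\omega$ equal arcs, one of which lies in $P$. Put $N=\lfloor m/(3\omega)\rfloor$, and choose vertices $w_1,\dots,w_N$ on this arc at consecutive distances $6$.

Some $u\in S_0\setminus\{s,t\}$ fails to commute with $s$ or with $t$. The projection of the root $\alpha_u$ to the plane of $\alpha_s,\alpha_t$ has squared norm at least $1/(4\sin^2(\pi/m))$. For $i\ne j$, the element $w_i^{-1}w_j$ rotates this plane by $2\pi l/m$ with $3\le l\le m-3$. Hence
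\[
(w_i\alpha_u,w_j\alpha_u)\le1-\frac{\sin^2(3\pi/m)}{2\sin^2(\pi/m)}\le-1.
\]
So no two of the positive roots $w_i\alpha_u$ are negative at the same point of the Tits cone. If $w_iu\notin P$, then $w_i\alpha_u$ is one of $\beta_1,\dots,\beta_k$. If $w_iu\in P$, then $w_i\alpha_u$ is negative on an extreme ray of $\mathcal K$. Thus $N\le n+2^n$.

(3) A hyperbolicity constant of the Cayley graph of $W_0$ is computable (\cite{P}). Below, ``bounded'' means bounded by a computable constant. For a reflection $r$, let $Z_r$ be the set of ends of the edges it inverts. The sets $Z_r$ are quasiconvex with bounded constant. A vertex $x$ satisfies $d(x,Z_r)\le d(x,rx)\le2d(x,Z_r)+1$. If $rr'$ has finite order, then $Z_r$ and $Z_{r'}$ are at bounded distance, because both meet a coset of a finite standard parabolic subgroup.

Let $s,t\in S$, and let $\gamma$ be a shortest path from $Z_s$ to $Z_t$. For $u\in S$, let $I_u\subset\gamma$ be the interval spanned by the nearest point projection of $Z_u$. The intervals $I_s$ and $I_t$ lie at bounded distance from the two ends of $\gamma$. If $\gamma$ is long, there is a long segment $J$ between them whose interior contains no endpoint of any $I_u$. Write $S=A\sqcup T\sqcup B$ according as $I_u$ lies before $J$, contains $J$ or lies after $J$. Then $s\in A$ and $t\in B$, and no edge of the diagram joins $A$ to $B$.

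The elements of $T$ move the ends of $J$ by at most a bounded amount $b$. A reflection $r\in W_T$ of $T$-length less than $2N$ moves them by at most $2Nb$. If $J$ is long compared with $2Nb$, quasiconvexity of $Z_r$ shows that $r$ moves the midpoint of $J$ by at most a bounded amount $b'$, independent of $N$. Take $N$ larger than the cardinality of a ball of radius $b'$. Then $W_T$ has fewer than $N$ reflections of length less than $2N$. So it has no element of length $N$, and it is finite. But then $W=W_{A\cup T}*_{W_T}W_{T\cup B}$ is not one-ended.

Hence the sets $Z_u$, $u\in S$, are pairwise at bounded distance. Take the one farthest from $1$, and let $x$ be its point nearest to $1$. By hyperbolicity, $x$ is at bounded distance from all of them. So $x^{-1}Sx$ lies in a ball of bounded radius.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Each of the two conditions implies commensurability. Conversely, let $W$ and $W'$ be commensurable. If neither is arithmetic, Theorem~\ref{thm1} gives (1). If one of them is arithmetic, the closure of its commensurator is not totally disconnected. It contains both groups, so Lemma~\ref{lem:dich} gives (2).

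The algorithm first tests arithmeticity. If $W$ is a cocompact reflection group of $\HH^d$, then $S$ is the set of reflections in the facets of a compact polytope, by \cite{CD}. Such a polytope exists if and only if the diagram satisfies Vinberg's compactness condition and admits a Gram matrix of signature $(d,1)$ (\cite{V}). The existence of this matrix is a first order statement over the reals. Tarski's procedure decides it and produces a matrix with algebraic entries. From the matrix, Vinberg's criterion decides arithmeticity and gives the field and the quadratic form. Two arithmetic groups are commensurable exactly when they have the same field and similar forms, which is decided by finitely many local invariants (\cite{V}, \cite{Macl}). If only one of the two groups is arithmetic, they are not commensurable.

Suppose that neither is arithmetic. List the finitely many irreducible hyperbolic systems $(W_0,S_0)$ which satisfy the bounds (1) and (2) of Lemma~\ref{lem:bound} for $W$. For each of them, list the subgroups generated by reflections in the ball given by Lemma~\ref{lem:bound}(3), for $n=|S|$ and for $n=|S'|$. These subgroups are quasiconvex, because length in the canonical generators of a reflection subgroup is at most length in $W_0$. So we can decide which of them have finite index (\cite{KMW}), compute presentations for those, and test them for isomorphism with $W$ and $W'$ (\cite{DG}). By Theorem~\ref{thm1} and Lemma~\ref{lem:bound}, $W$ and $W'$ are commensurable if and only if both are found in the same $W_0$.
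\end{proof}

\end{document}
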